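# The Shafarevich conjecture for hypersurfaces in tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Shafarevich conjecture for nondegenerate hypersurfaces in tori, for every Newton polytope, in every dimension and over every number field. We also prove that a smooth projective hypersurface over a ring of $S$-integers is determined, up to finitely many possibilities, by one smooth hyperplane section, and that affine varieties with proper period map have finitely many integral points. These results follow from a higher-dimensional form of Siegel's theorem whose hypothesis is the growth of monodromy orbits in level covers.

## 1. Results

Throughout, $K\subset\mathbb C$ is a number field, $S$ is a finite set of places containing the archimedean ones, and $\mathcal O_S$ is the ring of $S$-integers.

### Hypersurfaces in tori

Let $P\subset\mathbb R^m$ be a lattice polytope of dimension $m\ge1$. Let $f=\sum_{a\in P\cap\mathbb Z^m}c_ax^a$ be a Laurent polynomial over a field $k$, and write $f_\sigma$ for its part supported on a face $\sigma$. We call $f$ *nondegenerate* if, for every face $\sigma$ (including the vertices and $P$), the polynomials
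$$f_\sigma,\ x_1\partial_1f_\sigma,\ \dots,\ x_m\partial_mf_\sigma$$
have no common zero in $(\bar k^*)^m$.

**Theorem A.** *The Laurent polynomials over $\mathcal O_S$ that are supported in $P$ and nondegenerate modulo every prime outside $S$ form finitely many orbits under*
$$f\mapsto u_0f(u_1x_1,\dots,u_mx_m),\qquad u_i\in\mathcal O_S^*.$$
*Thus, up to translation, only finitely many nondegenerate hypersurfaces in $\mathbb G_{\mathrm m,K}^m$ with Newton polytope $P$ have good reduction outside $S$.*

This problem was formulated by Ji [Ji], who has the best previous result. Using the method of Lawrence–Venkatesh [LV] and Lawrence–Sawin [LS], he proved finiteness for primitive hypersurfaces under a big monodromy hypothesis and numerical conditions on Hodge numbers. He verified these for $m\ge500000$ and certain large boxes with a corner removed. For a much wider class of polytopes, Chiu [Ch] proved a subpolynomial bound on the number of solutions of bounded height. Theorem A has no hypothesis on $m$ or $P$.

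### Hypersurfaces in affine and projective space

**Theorem B.** *Let $\Phi\in K[x_1,\dots,x_m]$ be a nonsingular form of degree $d\ge2$. Consider the polynomials $f\in\mathcal O_S[x]$ with leading form $\Phi$ such that $f,\partial_1f,\dots,\partial_mf$ generate the unit ideal. They form finitely many classes under*
$$f\mapsto u^{-d}f(ux+a),\qquad u\in K^*,\ a\in K^m.$$

For $m=1$ this is the classical finiteness theorem for monic polynomials with unit discriminant, due to Birch–Merriman and Győry.

**Corollary C.** *Let $d,m\ge3$. Consider the smooth hypersurfaces $X\subset\mathbb P^m_{\mathcal O_S}$ of degree $d$ admitting linear subspaces $\mathbb P^2\subset\dots\subset\mathbb P^{m-1}$ over $\mathcal O_S$ such that each $X\cap\mathbb P^j$ is a smooth hypersurface over $\mathcal O_S$. They form finitely many linear isomorphism classes. In particular, there are only finitely many smooth surfaces of degree $d$ in $\mathbb P^3_{\mathcal O_S}$ having a plane section smooth over $\mathcal O_S$.*

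Javanpeykar and Loughran [JL] conjecture finiteness without the condition on linear sections. I do not prove that conjecture. It is known in Hodge level at most one [JL] and in a few further cases that reduce to abelian varieties, such as quartic and sextic surfaces and cubic fourfolds. For very large $m$ and $d$, Zariski non-density is known over $\mathbb Q$ [LV].

### The general theorems

For a closed subvariety $X\subset\mathbb A^r_K$, put $X(\mathcal O_S)=X(K)\cap\mathcal O_S^r$.

**Theorem D.** *If $X$ is smooth and affine, and $X(\mathbb C)$ carries a polarized integral variation of Hodge structure with proper period map, then $X(\mathcal O_S)$ is finite.*

This is predicted by the Lang–Vojta conjecture. The best general result was the bound $O(B^\varepsilon)$ for the number of integral points of height at most $B$ [ELV, BM].

For the underlying criterion, let $X$ be a geometrically irreducible affine variety of dimension $n\ge1$. Over $\overline{\mathbb Q}$, choose a proper birational morphism $\mu:Z\to X$ with $Z=\overline Z\smallsetminus D$, where $\overline Z$ is smooth and projective and $D=\sum D_i$ has simple normal crossings. Let $\tau_i\in\pi_1(Z(\mathbb C))$ be a small loop around $D_i$.

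**Theorem E.** *If every $\tau_i$ has infinite conjugacy class in the profinite completion of $\pi_1(Z(\mathbb C))$, then $X(\mathcal O_S)$ is not Zariski dense.*

For curves, this is Siegel's theorem. All our results are ineffective.

### Origin of the method

The starting point is the idea of Fu [Fu], related to that of [ELV]. One lifts the points to level covers, which are large because monodromy orbits are large. One controls the heights of the lifts, and then chooses the level to suit an auxiliary-polynomial estimate.

Fu uses orbits of subspaces of torsion points and the determinant method, and obtains polylogarithmic counts. We use the orbits of the loops $\tau_i$. Their growth makes each boundary component small relative to the cover. This lets us replace the determinant method by the Subspace Theorem and obtain finiteness.

Our use of the Subspace Theorem follows Corvaja and Zannier's proof of Siegel's theorem [CZ], a method developed further by Levin, Autissier and Ru–Vojta. Étale covers were applied to integral points in higher dimension in [AM, GP]. The idea of using all torsion characters at once comes from [LS].

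## 2. Proof of Theorem E

Heights $h$ are absolute and logarithmic, and local Weil functions $\lambda_{\,\cdot\,,v}$ are normalized accordingly. We may enlarge $K$ and $S$ at any time.

**Step 1: heights.** Choose a very ample divisor $A$ on $\overline Z$ such that every $A+D_i$ is globally generated. Let $x=\mu(z)$ be an integral point lying in a suitable dense open set over which $\mu$ is an isomorphism. Then
$$h_A(z)\le c_1h(x)+O(1),\qquad h(x)\le c_2\sum_{v\in S}\lambda_{D,v}(z)+O(1).\tag{1}$$
The first inequality holds because $\mu^{-1}$ is a rational map. In the second, $c_2$ bounds the pole orders along $D$ of the coordinates of $X$. The positive constants $c_1,c_2$ do not depend on $K$ or $S$. Fix an integer $b>4c_1c_2$.

**Step 2: the cover.** By hypothesis there is a finite quotient $G$ of $\pi_1(Z(\mathbb C))$ in which, for each $i$, the conjugacy class of $\tau_i$ has more than
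$$2n^2(b+1)^n\,\frac{A^{n-1}\cdot D_i}{A^n}\tag{2}$$
elements. Let $Y\to Z$ be the corresponding Galois étale cover, which is defined over $\overline{\mathbb Q}$. Let $\pi:\overline Y\to\overline Z$ be the normalization of $\overline Z$ in $Y$.

Locally analytically, $\overline Y$ is obtained by extracting roots of the coordinates defining $D$ and dividing by a finite diagonal group. So $\overline Y$ is Cohen–Macaulay and $\pi$ is flat. Also $\pi^{-1}(D_i)$ is locally irreducible, so its irreducible components are disjoint. Therefore
$$\pi^*D_i=E_{i,1}+\dots+E_{i,M_i},$$
where the $E_{i,j}$ are disjoint effective Cartier divisors with irreducible supports. They may be nonreduced, and $G$ permutes them transitively.

Lifting a small loop near a general point of $E_{i,j}$ gives an element of $G$. This assignment maps the set of components equivariantly onto the conjugacy class of $\tau_i$. Hence $M_i$ exceeds (2).

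**Step 3: auxiliary sections.** Put $L=\pi^*A$ and $V=H^0(\overline Y,NL)$. As $N\to\infty$,
$$\ell:=\dim V=|G|\,A^n\frac{N^n}{n!}+O(N^{n-1}).$$
Let $E=E_{i,j}$. By disjointness, $\mathcal O(E)|_E=\pi^*\mathcal O(D_i)|_E$. For $0\le k<bN$, transitivity and the projection formula give
$$
\begin{aligned}
h^0\big(E,(NL-kE)|_E\big)
&=M_i^{-1}\,h^0\big(D_i,\ \pi_*\mathcal O_{\overline Y}\otimes\mathcal O(NA-kD_i)\big)\\
&\le M_i^{-1}\,h^0\big(D_i,\ \pi_*\mathcal O_{\overline Y}\otimes\mathcal O((b+1)NA)\big).
\end{aligned}
$$
The inequality holds because $\pi_*\mathcal O_{\overline Y}$ is locally free and $(bN-k)A+k(A+D_i)$ is globally generated. Summing over $k$, the codimension of $H^0(NL-bNE)$ in $V$ is at most
$$\frac{|G|}{M_i}\,b(b+1)^{n-1}(A^{n-1}\cdot D_i)\frac{N^n}{(n-1)!}+O(N^{n-1}).$$
By (2), we can fix $N$ so that this is at most $\ell/2n$ for every $E$.

Let $I$ be a set of the divisors $E_{i,j}$ having a common point. Then $|I|\le n$, and the members of $I$ have no common component. So $V$ has a basis $\mathcal B_I$ of which at least half lies in
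$$H^0\Big(NL-bN\sum_{E\in I}E\Big).$$

**Step 4: lifting the points.** After enlarging $K$ and $S$, all these objects are defined over $K$. Moreover, $Y\to Z\to X$ extends over $\mathcal O_S$ to a finite étale morphism followed by a proper one.

By properness, $z$ is an integral point of the model of $Z$. Its fibre in $Y$ therefore comes from a finite étale $\mathcal O_S$-algebra of degree $|G|$. By Hermite–Minkowski, one finite extension splits all these algebras. Enlarging $K$ once more, we may assume that each of the original points $z$ lifts to some $y\in Y(K)$.

**Step 5: the Subspace Theorem.** For each $y$ and $v\in S$, the divisors $E$ for which $\lambda_{E,v}(y)$ exceeds a suitable fixed constant have a common point. Call this set $I_v$; it may be empty. By Step 3,
$$\sum_{\sigma\in\mathcal B_{I_v}}\lambda_{\operatorname{div}\sigma,v}(y)\ \ge\ \frac{\ell}{2}\,bN\,\lambda_{D,v}(z)-O(1).$$

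The Subspace Theorem of Schmidt and Schlickewei [BG, Ch. 7] says the following. Given a basis $\mathcal B_v$ of linear forms on $\mathbb P^{\ell-1}_K$ for each $v\in S$, one has
$$\sum_{v\in S}\sum_{\sigma\in\mathcal B_v}\lambda_{\operatorname{div}\sigma,v}(p)\le(\ell+1)h(p)+O(1)$$
for all $K$-points $p$ outside finitely many hyperplanes.

Apply it to the image of $y$ under the morphism defined by $V$, for each of the finitely many choices of $(I_v)_{v\in S}$. The image of $\overline Y$ lies in no hyperplane. Hence, outside a proper closed subset,
$$\sum_{v\in S}\lambda_{D,v}(z)\le\frac4b\,h_A(z)+O(1).$$
By (1) and the choice of $b$, the height $h(x)$ is bounded there. Northcott's theorem finishes the proof. ∎

## 3. Infinitely many integral points give a special degeneration

Write $\mathbb D$ for a small disc with coordinate $t$, and $\mathbb D^*=\mathbb D\smallsetminus\{0\}$. We use three standard facts about polarizable integral variations of Hodge structure.

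* **(H1)** Over a smooth quasi-projective base, the Zariski closure of the monodromy group has semisimple identity component [De, 4.2.9; Sch, §7].
* **(H2)** Over such a base, the Hodge components of a global flat section are flat [Sch, 7.22].
* **(H3)** A variation over $\mathbb D^*$ with trivial monodromy extends over $\mathbb D$ (Griffiths; see [Sch, 4.11]).

**Proposition 1.** *Let $X\subset\mathbb A^r_K$ be closed, with $X(\mathcal O_S)$ infinite. Then there are a smooth connected quasi-projective variety $Z'$, a morphism $Z'\to X_{\mathbb C}$ and a holomorphic map $\mathbb D^*\to Z'$ with these properties.*

1. *The composite $\mathbb D^*\to\mathbb C^r$ is meromorphic at $0$ and has a pole there.*
2. *For every polarizable integral variation of Hodge structure on $Z'$, the monodromy $T$ around $\mathbb D^*$ has finite order and preserves the Hodge decomposition of every fibre over $\mathbb D^*$.*

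*Proof.* Replace $X$ by a positive-dimensional geometric component of the closure of $X(\mathcal O_S)$. By Theorem E, some $\tau_i$ has finite conjugacy class, and hence open centralizer, in the profinite fundamental group of $Z$. Let $Z'\to Z$ be the finite étale cover belonging to this centralizer. A punctured disc transverse to $D_i$ lifts to $Z'$. Property 1 holds because $\mu$ is proper.

Consider a variation on $Z'$. By construction, $T$ is central in its monodromy group modulo every integer, so $T$ is central. By (H1), it has finite order $q$. Being central, $T$ is also a global flat endomorphism. By (H2), its Hodge components are flat.

Pull back by $t=u^q$. By (H3), the Hodge filtration $F(u)$, written in a flat frame, extends to $u=0$. It satisfies $F(e^{2\pi i/q}u)=T^{\pm1}F(u)$. Thus the real operator $T$ preserves $F(0)$, and so has type $(0,0)$ at $u=0$. Its Hodge components are constant for $u\ne0$ and continuous at $0$. So $T$ has type $(0,0)$ for every $u$. ∎

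The same disc works for all variations at once. We will freely shrink it and replace $t$ by a power of $t$.

*Proof of Theorem D.* Suppose $X(\mathcal O_S)$ is infinite, and take the disc of Proposition 1. By (H3), the period map has a limit along it as $t\to0$. But the disc leaves every compact subset of $X(\mathbb C)$. This contradicts properness. ∎

## 4. Proof of Theorem A

### 4.1. Preliminaries

The first lemma is classical.

**Lemma 2.** *If the Hessian determinant of a holomorphic function $\varphi$ vanishes identically, then through each point of some nonempty open set there is a germ of a line on which $\nabla\varphi$ is constant.*

*Proof.* Work locally where the Hessian has maximal rank. The Hessian is symmetric, so its kernel is the annihilator of the tangent space to the image of $\nabla\varphi$. This annihilator is constant along each fibre of $\nabla\varphi$. So the fibres have constant tangent space of positive dimension. ∎

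For a Laurent polynomial $g$ over $\mathbb C$, put
$$U_g=\{x\in(\mathbb C^*)^m:g(x)\ne0\},\qquad \widetilde U_g=\{(z,w)\in\mathbb C^m\times\mathbb C:g(e^z)=e^w\}.$$
The map $(x,g)$ is a closed embedding of $U_g$ in $(\mathbb C^*)^{m+1}$, and $\widetilde U_g\to U_g$ is a $\mathbb Z^{m+1}$-cover. Each character $\rho:\mathbb Z^{m+1}\to\mathbb C^*$ therefore gives a local system $L_\rho$ on $U_g$.

Homology has compact supports and complex coefficients. For $\gamma\in H_m(\widetilde U_g)$, define the entire function
$$\Pi_\gamma(\beta,s)=\int_\gamma e^{\langle\beta,z\rangle-sw}\,dz_1\wedge\dots\wedge dz_m,\qquad(\beta,s)\in\mathbb C^m\times\mathbb C.$$

**Lemma 3.** *Suppose $g$ is supported in $P$ and its own Newton polytope has dimension $m$.*

*(a) We have $0<(-1)^m\chi(U_g)\le m!\operatorname{vol}P$, with equality on the right exactly when $g$ is nondegenerate for $P$.*

*(b) For $\rho$ in a dense Zariski open set, $H_i(U_g,L_\rho)=0$ for $i\neq m$, and $H_m(\widetilde U_g)\to H_m(U_g,L_\rho)$ is surjective. In particular $H_m(\widetilde U_g)\ne0$.*

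*(c) If $\Pi_\gamma\equiv0$, then $\gamma=0$.*

These facts are known; for the equality criterion in (a), see [Es]. We include short proofs.

*Proof.* (a) On a smooth closed $m$-dimensional subvariety of a torus, a monomial with general complex exponents has exactly $(-1)^m\chi$ critical points [Hu, Thm. 1]. So $(-1)^m\chi(U_g)$ is the number of solutions in $U_g$ of
$$x_i\partial_ig=\beta_ig\qquad(1\le i\le m)\tag{3}$$
for general $\beta$.

Suppose there are none. Then Lemma 2 applies to $\log g(e^z)$. For $z$ in an open set there is $v\ne0$ such that $g(e^{z+\lambda v})=ce^{\kappa\lambda}$ identically in $\lambda$. Choose $z$ so that no nonempty subsum of $g$ vanishes at $e^z$. Linear independence of exponentials forces $\langle a,v\rangle$ to be constant on the support of $g$. This contradicts the dimension hypothesis.

If $g$ is nondegenerate, equality on the right is the formula of Kouchnirenko and Khovanskii [Kh].

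Otherwise, regard (3) as $m$ sections of the ample, globally generated line bundle on the projective toric variety of $P$. Its degree is $m!\operatorname{vol}P$. Degeneracy gives a common zero of $g$ and all the $x_i\partial_ig$ on this variety, and this zero lies outside $U_g$. Every connected component of the common zero set of (3) contributes positively to the intersection number [Ful, §12.2]. Hence there are fewer than $m!\operatorname{vol}P$ solutions in $U_g$.

(b) Take a normal crossings compactification of $U_g$. Since $U_g$ is closed in the torus, one of $x_1,\dots,x_m,g$ has nonzero order along each boundary component. So a general $L_\rho$ has nontrivial monodromy around each of them, and its ordinary and compactly supported cohomology agree. As $U_g$ is smooth and affine, only degree $m$ survives.

The chain complex of $\widetilde U_g$ is homotopy equivalent to a bounded complex of finitely generated free $\mathbb C[\mathbb Z^{m+1}]$-modules. By generic freeness, its homology commutes with specialization at a general $\rho$. This gives surjectivity, and (a) then gives nonvanishing.

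(c) Differentiating $\Pi_\gamma$ at the origin gives $\int_\gamma Q\,dz=0$ for every polynomial $Q(z,w)$, and hence for every entire function $Q$. Now $\widetilde U_g$ is a closed submanifold of $\mathbb C^{m+1}$ on which $dz$ vanishes nowhere. By Cartan's Theorem B, the forms $Q\,dz$ give all holomorphic $m$-forms on $\widetilde U_g$, and these represent all of $H^m(\widetilde U_g)$. ∎

### 4.2. Reduction to a degeneration

Fix $m+1$ affinely independent vertices of $P$. For $f$ as in Theorem A, the coefficients at these vertices are $S$-units. The group $(\mathcal O_S^*)^{m+1}$ is finitely generated and acts on them through an integer matrix of nonzero determinant. So, after treating finitely many cases, we may fix these coefficients. We show that only finitely many $f$ remain.

Nondegeneracy says that $f,x_1\partial_1f,\dots,x_m\partial_mf$ have no common zero on the projective toric variety of $P$. This is an open condition over $\mathbb Z$. Over $\mathbb Q$ it is the nonvanishing of their resultant $\mathcal E(f)$, the principal $A$-determinant [GKZ, Ch. 10]. The same is then true away from finitely many primes.

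After enlarging $S$, our polynomials are therefore integral points of the affine variety $X$ of nondegenerate polynomials with the prescribed vertex coefficients. Its coordinates are the $c_a$ and $1/\mathcal E$. Suppose there are infinitely many. Proposition 1 gives a family $f_t\in X(\mathbb C)$, meromorphic in $t$, with no limit in $X$ as $t\to0$.

Choose a lower facet of the convex hull of the points $(a,\operatorname{ord}_tc_a)$. After replacing $t$ by a power, it gives $(\nu_0,\nu)\in\mathbb Z\times\mathbb Z^m$ such that
$$g_t(x)=t^{\nu_0}f_t(t^{\nu_1}x_1,\dots,t^{\nu_m}x_m)$$
is holomorphic at $t=0$ and the Newton polytope of $g_0$ has dimension $m$.

**Claim.** *The polynomial $g_0$ is nondegenerate for $P$.*

The Claim implies the theorem. It shows that the vertex coefficients of $g_0$ are nonzero. So $\nu_0+\langle\nu,a\rangle=0$ at the $m+1$ chosen vertices, and $(\nu_0,\nu)=0$. Then $f_t\to g_0\in X$, a contradiction.

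### 4.3. Proof of the Claim

Write $U_t=U_{g_t}$ and $\widetilde U_t=\widetilde U_{g_t}$. By nondegeneracy, these form locally trivial fibrations over $\mathbb D^*$. Fix a small $t_0\ne0$, and let $T$ denote monodromy.

**Step 1: a period identity.** We show that
$$\Pi_{T\gamma}\,\Pi_{\gamma'}=\Pi_\gamma\,\Pi_{T\gamma'}\qquad\text{for all }\gamma,\gamma'\in H_m(\widetilde U_{t_0}).\tag{4}$$

For nondegenerate $f$ and $N\ge1$, the polynomial $y^N-f(u_1^N,\dots,u_m^N)$ is nondegenerate for the pyramid with base $NP$ and apex $(0,N)$. Its zero locus has smooth closure $V_N(f)$ in a smooth projective toric variety depending only on $P$ and $N$. So $H^m(V_N(f))$ is a polarizable integral variation, with an action of $\mu_N^{m+1}$.

By Proposition 1, the monodromy of $H^m(V_N(f_t))$ preserves the Hodge decomposition. The varieties $V_N(f_t)$ and $V_N(g_t)$ are identified by scaling with powers of $t^{1/N}$. So their monodromies differ by an element of $\mu_N^{m+1}$. Hence the monodromy of $H^m(V_N(g_t))$ also preserves the Hodge decomposition. It commutes with $\mu_N^{m+1}$.

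By [Kh], the holomorphic $m$-forms on $V_N$ have a basis of residues indexed by the interior lattice points of the pyramid. Explicitly, the basis is
$$\omega_{\beta,s}=u^{N\beta}y^{-Ns}\,\frac{du_1}{u_1}\wedge\dots\wedge\frac{du_m}{u_m},$$
where $(\beta,s)\in\frac1N\mathbb Z^{m+1}$, $0<s<1$ and $\beta\in s\cdot\operatorname{int}P$. The character of $\omega_{\beta,s}$ is $(\beta,-s)$ modulo $\mathbb Z^{m+1}$. If $s\cdot\operatorname{diam}P<1$, no other basis element has this character. Then $\omega_{\beta,s}$ is an eigenvector of monodromy.

The map $(z,w)\mapsto(e^{z/N},e^{w/N})$ from $\widetilde U_t$ to $V_N(g_t)$ pulls $\omega_{\beta,s}$ back to $N^{-m}e^{\langle\beta,z\rangle-sw}dz$. Therefore $\Pi_{T\gamma}(\beta,s)=c_{\beta,s}\Pi_\gamma(\beta,s)$, with $c_{\beta,s}$ independent of $\gamma$.

Letting $N$ vary, we obtain (4) at every rational point of a nonempty open subset of $\mathbb R^{m+1}$. Both sides are entire, so (4) holds identically.

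**Step 2: the monodromy is trivial.** By Lemma 3(b) and (c), some compact cycle in $\widetilde U_0$ has a nonzero period. The family $\{g_t(e^z)=e^w\}\to\mathbb D$ is a submersion. So this cycle extends to a continuous family of cycles over a neighbourhood of $0$.

Taking $t_0$ small enough, we obtain $\gamma'$ with $T\gamma'=\gamma'$ and $\Pi_{\gamma'}\not\equiv0$. Now (4) and Lemma 3(c) show that $T$ is the identity on $H_m(\widetilde U_{t_0})$. By Lemma 3(b), for general $\rho$,
$$\Lambda(\rho):=\sum_i(-1)^i\operatorname{tr}\big(T\mid H_i(U_{t_0},L_\rho)\big)=\chi(U_{t_0}).\tag{5}$$

**Step 3: Euler characteristics.** Let $\mathcal U=\bigcup_{t\in\mathbb D}U_t$, which is smooth over $\mathbb D$. Embed it as a dense open subset of a manifold proper over $\mathbb D$. We may arrange that the boundary is a divisor whose union with the special fibre has simple normal crossings.

For a component $E$ of the special fibre, let $m_E$ be its multiplicity. Let $E^\circ$ be the set of its points lying on no other component of this union. Let $o_E\in\mathbb Z^{m+1}$ be the vector of orders of $(x_1,\dots,x_m,g)$ along $E$.

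A'Campo's formula [AC] with coefficients in $L_\rho$ reads, with the appropriate sign convention for $L_\rho$,
$$\Lambda(\rho)=\sum_{m_E=1}\chi(E^\circ)\,\rho(o_E).\tag{6}$$
The proof is the same as for constant coefficients. The number $\Lambda(\rho)$ is the integral of the local Lefschetz numbers over the special fibre with respect to Euler characteristic. At a point lying on $k$ components, the local nearby fibre has the homotopy type of
$$\Big\{\theta\in(S^1)^k:\prod_j\theta_j^{m_j}=1\Big\},$$
where $m_j=0$ for horizontal components. Monodromy acts by a translation. This translation can be chosen without fixed points unless $k=1$ and $m_1=1$. In that remaining case the local trace is $\rho(o_E)$. This gives (6).

Since $\mathcal U$ is closed in $(\mathbb C^*)^{m+1}\times\mathbb D$, the only component with $o_E=0$ is the closure of $U_0$. For it, $m_E=1$ and $E^\circ=U_0$. Comparing the constant terms of (5) and (6) as Laurent polynomials in $\rho$, we get
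$$\chi(U_0)=\chi(U_{t_0})=(-1)^m\,m!\operatorname{vol}P.$$
By Lemma 3(a), $g_0$ is nondegenerate. This proves the Claim and Theorem A. ∎

## 5. Proofs of Theorem B and Corollary C

### 5.1. Reduction to critical values

A complex polynomial with leading form $\Phi$ has $(d-1)^m$ critical points, counted with their Milnor numbers. Its fibres are transverse to the hyperplane at infinity. So it is a locally trivial fibration away from its critical values, and this remains true in families.

**Lemma 4.** *If $g$ has leading form $\Phi$ and all its critical values are $0$, then $g(x)=\Phi(x+a)$ for some $a$.*

*Proof.* Let $G$ be the homogenization of $g$. The hypersurface $G=0$ has isolated singularities, none at infinity, whose Milnor numbers $\mu_p$ sum to $(d-1)^m$. The degree of its projective gradient map is $(d-1)^m-\sum\mu_p=0$ [DP]. So the Hessian determinant of $G$ vanishes.

By Lemma 2, for $p$ in an open set there is $v\neq0$ such that $\nabla G(p+\lambda v)$ is constant in $\lambda$. The leading coefficient gives $\nabla G(v)=0$, which leaves finitely many possibilities for $[v]$. So one such $v$ satisfies $\partial_v\nabla G\equiv0$. By homogeneity, $\partial_vG\equiv0$. Thus $G=0$ is a cone whose vertex $[v]$ is not at infinity. ∎

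Translation changes the degree $d-1$ part of $f$ by a linear combination of the independent forms $\partial_i\Phi$. Fix a complement to their span. Let $W$ be the affine space of polynomials with leading form $\Phi$ whose degree $d-1$ part lies in this complement. After enlarging $S$, each $f$ in Theorem B has an $\mathcal O_S$-translate in $W(\mathcal O_S)$.

After a further enlargement depending only on $\Phi$, the algebra $\mathcal O_S[x]/(\partial_1f,\dots,\partial_mf)$ is free of rank $(d-1)^m$, with a fixed monomial basis. Let $\delta(f)$ be the norm of $f$ in this algebra. It is a polynomial function on $W$, equal to the product of the critical values with multiplicity. By hypothesis it is an $S$-unit.

The substitution $f\mapsto u^{-d}f(ux)$ preserves $W$ and multiplies $\delta$ by $u^{-d(d-1)^m}$. So it suffices to show that $X=\{f\in W:\delta(f)=\delta_0\}$ has finitely many integral points for each $\delta_0\ne0$.

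Suppose not, and take $f_t$ from Proposition 1. After replacing $t$ by a power, its critical values are meromorphic functions of $t$.

**Claim.** *All critical values of $f_t$ have the same order at $t=0$.*

Grant the Claim. The product of the critical values is constant, so they are bounded. Since $f_t$ has a pole, there is a rational $\nu>0$ such that $t^{\nu d}f_t(t^{-\nu}x)$ converges to some $g\in W$ with $g\ne\Phi$. All critical values of $g$ are $0$. By Lemma 4 and the definition of $W$, we get $g=\Phi$. This contradiction proves Theorem B.

### 5.2. Proof of the Claim

Now put
$$\widetilde U_t=\{(x,w)\in\mathbb C^m\times\mathbb C:f_t(x)=e^w\},\qquad \Pi_\gamma(s)=\int_\gamma e^{-sw}dx,$$
where $\gamma\in H_m(\widetilde U_{t_0})$, $dx=dx_1\wedge\dots\wedge dx_m$, and $t_0\neq0$ is small.

**Step 1: identity (4) holds again.** Let $s$ be rational with $m/d<s<(m+1)/d$. Then $s\notin\mathbb Z$. Choose $r\geq1$ such that $N=rd$ satisfies $Ns\in\mathbb Z$. Define integers $k,i,j$ by
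$$k=\lceil s\rceil,\qquad i+1=N(k-s),\qquad j+1=r(ds-m).$$
Then $0\le i\le N-2$, $0\le j\le r-2$, and $i+j=kN-rm-2$.

Let $F$ be the homogenization of a polynomial $f$ with $\delta(f)\ne0$. The equation
$$G=y^N-F(x_0^r,x_1,\dots,x_m)=0$$
defines a quasi-smooth hypersurface $V(f)\subset\mathbb P(1,1,r,\dots,r)$. Its primitive middle cohomology forms a polarizable integral variation. The group $\mu_N$ acts on it through $y$.

By the Griffiths–Steenbrink theorem [St], step $m+1-k$ of the Hodge filtration is spanned by the residues of the forms $Q\,\Omega/G^k$. Here $\Omega$ is the standard weighted projective volume form, and $Q$ has weighted degree $kN-rm-2$. The only monomial of this degree whose $y$-exponent is congruent to $i$ modulo $N$ is $y^ix_0^j$.

So the residue of $y^ix_0^j\Omega/G^k$ spans a $\mu_N$-eigenspace of this step. By Proposition 1, monodromy multiplies it by a scalar.

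Pull this class back along $(x,w)\mapsto(y,x_0,x)=(e^{w/N},1,x)$. Taking the residue in the variable $y^N$ gives
$$\pm\frac1N\binom{k-s-1}{k-1}e^{-sw}dx.$$
The constant is nonzero because $s\notin\mathbb Z$. Hence (4) holds for all rational $s$ in an interval, and therefore identically.

We will see below that some $\Pi_\gamma$ is nonzero. So there is a meromorphic function $c(s)$ such that
$$\Pi_{T\gamma}=c(s)\,\Pi_\gamma\qquad\text{for all }\gamma.\tag{7}$$

**Step 2: cycles attached to extreme critical values.** Let $a$ be the largest (respectively smallest) order of a critical value of $f_t$, and put $h_t=t^{-a}f_t$. The critical values of $h_t$ converge in $\mathbb P^1$, and none tends to $0$ (respectively $\infty$).

Let $c_0\in\mathbb C^*$ be a limit of smallest (respectively largest) modulus. Take a small closed disc $B\subset\mathbb C^*$ centred at $c_0$ that contains no other limit. Let $b\in\partial B$ have smallest (respectively largest) modulus, and let $C$ be the circle through $b$ centred at $0$.

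For small $t$, going $d$ times around $C$ acts trivially on the homology of $h_t^{-1}(b)$. In the first case, $C$ encloses no critical value. In the second, it encloses all of them, so its monodromy is that of the homogeneous form $\Phi$ and has order dividing $d$.

The finite-dimensional spaces $H_m(h_t^{-1}(B),h_t^{-1}(b))$ form a local system on $\mathbb D^*$. Let $M$ be its monodromy. To a class $\Gamma$ in this space we attach a class $\gamma(\Gamma)\in H_m(\widetilde U_t)$ as follows:

1. Lift $\Gamma$, using fixed branches of $\log t$ and of the logarithm on $B$.
2. Add the tube swept out by $\partial\Gamma$ over $d$ turns of $C$.
3. Subtract the lift of $\Gamma$ on the sheet reached.

The resulting chain can be closed up inside one fibre of $h_t$. Its class is well defined because this fibre is affine of dimension $m-1$, and so has $H_m=0$.

When $t$ goes once around $0$, the class $\Gamma$ becomes $M\Gamma$, and $w=a\log t+\log h_t$ increases by $2\pi\sqrt{-1}\,a$. Therefore
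$$\Pi_{T\gamma(\Gamma)}(s)=e^{-2\pi\sqrt{-1}\,as}\,\Pi_{\gamma(M\Gamma)}(s).\tag{8}$$

**Step 3: some $\Pi_{\gamma(\Gamma)}$ is nonzero.** Among the critical values of $h_{t_0}$ in $B$, choose one of smallest (respectively largest) modulus. For small $t_0$, the radial path $R$ from it to $0$ (respectively $\infty$) meets no other critical value.

At a critical point above this value, there is a vanishing cycle $\eta$ with
$$\phi(\tau):=\int_{\eta(\tau)}\frac{dx}{dh_{t_0}}\not\equiv0.$$
For $m=1$ this is immediate. For $m\ge2$, the theorem of Brieskorn and Sebastiani [Ma] says that a germ of an $m$-form whose vanishing periods are all zero lies in $dh_{t_0}\wedge d\Omega^{m-2}$. Such a form vanishes at the critical point, whereas $dx$ does not.

Let $\Gamma$ be the thimble of $\eta$ along $R$ up to $\partial B$, continued along the short arc to $b$. Deform $C$ towards $0$ (respectively $\infty$), where $\phi$ has moderate growth. For $\operatorname{Re}s\ll0$ (respectively $\operatorname{Re}s\gg0$), this gives
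$$\Pi_{\gamma(\Gamma)}(s)=\pm\,t_0^{-as}\big(1-e^{-2\pi\sqrt{-1}\,ds}\big)\int_R\tau^{-s}\phi(\tau)\,d\tau.$$
By injectivity of the Mellin transform, this is not identically zero.

**Step 4: conclusion.** For $s$ outside a discrete set, the linear functional $\Gamma\mapsto\Pi_{\gamma(\Gamma)}(s)$ is nonzero. By (7) and (8), the number $c(s)e^{2\pi\sqrt{-1}\,as}$ is then an eigenvalue of $M$. So this meromorphic function is a nonzero constant.

This holds for both the largest and the smallest order $a$, with the same function $c(s)$. Hence the two orders are equal. This proves the Claim and Theorem B. ∎

### 5.3. Proof of Corollary C

We use two known facts from [JL, Thm. 1.1 and §2.1].

* Smooth plane curves of degree $d$ over $\mathcal O_S$ form finitely many $K$-linear isomorphism classes. This rests on Faltings's theorem.
* For smooth hypersurfaces of degree $d\ge3$ and positive dimension, the scheme of linear isomorphisms is finite over the base. This rests on a theorem of Benoist. Hence $K$-linear isomorphisms extend over $\mathcal O_S$.

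By the second fact it suffices to count classes over $K$, and we may enlarge $S$ so that $\mathcal O_S$ is principal.

We argue by induction on $m$, starting from plane curves. By induction, the sections $X\cap\mathbb P^{m-1}$ form finitely many classes over $\mathcal O_S$. After an integral change of coordinates and scaling by a unit, $X$ therefore has an equation $F$ such that $\Phi=F(0,x)$ belongs to a finite list. Since $X$ is smooth over $\mathcal O_S$, the polynomial $F(1,x)$ satisfies the hypothesis of Theorem B. So there are finitely many classes of $X$. ∎
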